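\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Accelerated Parallel Simulation and the\\ Sharp Adaptive Complexity of Log-concave Sampling}
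\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The adaptive complexity of a sampler is the number of rounds of parallel oracle queries that it makes. For smooth strongly log-concave distributions on $\R^d$ with condition number $\kappa$, the best known bound at accuracy $\varepsilon$ is $\tO(\kappa\log(d/\varepsilon))$. We reduce it to $\cO(\sqrt\kappa\,(\log(\kappa d)+\log\log(1/\varepsilon)))$, using $\kappa^2d\,\mathrm{polylog}(\kappa d/\varepsilon)$ queries per round, and we prove a matching lower bound $\Omega(\sqrt\kappa\log d)$ for $2\le\kappa\le d^{1/2-c}$. For fixed $\kappa$ and $\varepsilon$ the two bounds agree in the leading constant: with polynomially many queries per round, the optimal number of rounds is $(1+o(1))\log d\big/\big(2\log\frac{1}{1-1/\sqrt\kappa}\big)$. The algorithm runs an accelerated first-order method on a whole Langevin trajectory and removes the remaining error by rejection sampling.
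\end{abstract}

\section{Introduction}

Our task is to draw a sample from a density $\pi\propto e^{-f}$ on $\R^d$, where $f$ is smooth and strongly convex with condition number $\kappa$ and is accessible through an oracle. This is the standard benchmark for the sampling methods used in statistics and machine learning \citep{chewi}.

Most algorithms for the task simulate a Markov process that converges to $\pi$, such as Langevin dynamics \citep{vw} or the proximal sampler \citep{lst,ccsw}. Recent accelerated samplers need $\tO(\sqrt\kappa\,d^{1/4})$ queries from a warm start \citep{cclz,ygc}, and $d^{o(1)}$ queries suffice for $\kappa=2$ at constant accuracy \citep{openai}. However, the total number of queries must be superpolylogarithmic in $d$ \citep{zsuz}. Logarithmically many rounds can therefore be reached only by querying in parallel.

Parallel midpoint and Picard methods use a number of rounds that is quadratic in $\log(d/\varepsilon)$ \citep{sl,acv,yd}. \citet{zs} lowered this to $\tO(\kappa\log(d/\varepsilon))$ by updating different time slices concurrently, and asked whether parallelism can also help with $\kappa$. \citet{dog} then proved that $\Omega_\kappa(\log d)$ rounds are necessary. The coefficient of $\log d$ in that lower bound stays bounded as $\kappa\to\infty$, while in the upper bound it grows like $\kappa\log\kappa$. \citet{dog} lists as open the true coefficient, the optimal dependence on $\varepsilon$, and the number of queries needed when fewer rounds are allowed. We address the following question.
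\begin{center}
\emph{How many rounds does log-concave sampling need, as a function of $d$, $\kappa$ and $\varepsilon$?}
\end{center}

\subsection*{Our Contributions}
We call the largest number of queries in a round the \emph{width}. Throughout, we write
\begin{equation}\label{eq:notation}
\theta=\frac1{\sqrt\kappa},\qquad \rho=1-\theta,\qquad \gamma=\log\frac1\rho\ \ge\ \frac1{\sqrt\kappa},\qquad T=\Big\lceil4\log\frac{10\kappa d}{\varepsilon}\Big\rceil .
\end{equation}

\paragraph{Accelerated parallel sampling.}
We give a sampler with $\KL$ error $\varepsilon^2$ that uses $\cO(\sqrt\kappa\log(\kappa dT))$ rounds. Relative to \citet{zs}, the factor $\kappa$ becomes $\sqrt\kappa$ and $\log(1/\varepsilon)$ becomes $\log\log(1/\varepsilon)$. With approximate gradients, the width is larger than theirs by one logarithmic factor (Theorem~\ref{thm:score}). With exact gradients and function values, the width is also polylogarithmic in $1/\varepsilon$ (Theorem~\ref{thm:high}). At the cost of a further factor $(\kappa/\varepsilon)^{1/d}$ in the width, the number of rounds does not depend on $\varepsilon$ at all. Table~\ref{tab} gives a comparison.

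\paragraph{A matching lower bound.}
We prove that $\Omega(\sqrt\kappa\log d)$ rounds are necessary at polynomial width when $2\le\kappa\le d^{1/2-c}$ (Theorem~\ref{thm:lower}). When $\kappa$ is fixed or grows as $d^{o(1)}$, the optimal number of rounds is $(1+o(1))\frac{\log d}{2\gamma}$. At width $\exp(d^q)$ with $0<q<1$, it is $(1-q+o(1))\frac{\log d}{2\gamma}$ (Corollary~\ref{cor:sharp}). This locates the threshold asked for by \citet{dog}, and confirms the stretched-exponential form of the tradeoff suggested there.

\begin{table}[t]
\centering\small
\caption{Parallel sampling from strongly log-concave distributions with known mode. Here $T=\Theta(\log(10\kappa d/\varepsilon))$. The first row also holds under a log-Sobolev inequality. The lower bounds are for constant error, and the last row assumes $2\le\kappa\le d^{1/2-c}$.}\label{tab}
\medskip
\begin{tabular}{llll}
\toprule
Work & Measure & Rounds & Width\\
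\midrule
\citet[Theorem 13]{acv} & $\KL$ & $\tO(\kappa\log^2(d/\varepsilon))$ & $\mathrm{poly}(\kappa)\,d/\varepsilon^2$\\
\citet[Corollary 4.3]{zs} & $\KL$ & $\tO(\kappa\log(d/\varepsilon))$ & $\cO(\kappa^2dT/\varepsilon^2)$\\
Theorem~\ref{thm:score} (approximate gradients) & $\KL$ & $\cO(\sqrt\kappa\log(\kappa dT))$ & $\cO(\kappa^2dT^2/\varepsilon^2)$\\
Theorem~\ref{thm:high} (values and gradients) & $\KL$ & $\cO(\sqrt\kappa\log(\kappa dT))$ & $\cO(\kappa^2(d+T)T^6)$\\
\midrule
\citet{dog} & $\TV$ & $\Omega_\kappa(\log d)$ & $\mathrm{poly}(d)$\\
Theorem~\ref{thm:lower} & $\TV$ & $\Omega(\sqrt\kappa\log d)$ & $\mathrm{poly}(d)$\\
\bottomrule
\end{tabular}
\end{table}

\section{Problem Set-up}

\subsection{Log-concave Sampling}

\paragraph{Function class.}
Let $f\in C^2(\R^d)$ satisfy $\alpha I\preceq\nabla^2f\preceq\beta I$ for known $0<\alpha<\beta$, and let $\kappa=\beta/\alpha$. Replacing $f$ by $f(\cdot/\sqrt\alpha)$, we may take $\alpha=1$.

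\begin{assumption}\label{ass}
$I\preceq\nabla^2f\preceq\kappa I$ with $\kappa>1$, and $\|\nabla f(0)\|\le\sqrt d$.
\end{assumption}

The second condition holds after a translation if the minimizer $x_{\min}$ is known, as in \citet[Corollary 4.3]{zs} and \citet{dog}. It implies $\|x_{\min}\|\le\sqrt d$.

\paragraph{Oracles.}
A \emph{$\delta$-accurate score} is a measurable map $s:\R^d\to\R^d$ with $\|s(x)-\nabla f(x)\|\le\delta$ for all $x$. Before rescaling, this corresponds to an error of $\sqrt\alpha\,\delta$. The \emph{exact first-order oracle} returns $(f(x),\nabla f(x))$.

\paragraph{Measures of the output.}
We write $\KL(\nu\|\pi)=\E_\nu\log(\nu/\pi)$ and $\FI(\nu\|\pi)=\E_\nu\|\nabla\log(\nu/\pi)\|^2$. Our upper bounds give $\KL(\nu\|\pi)\le\varepsilon^2$ for $\varepsilon\in(0,1]$. By the Pinsker and Talagrand inequalities, this implies $\TV(\nu,\pi)\le\varepsilon$ and $\mathsf W_2(\nu,\pi)\le\sqrt2\,\varepsilon$. Our lower bound is for $\TV$.

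\paragraph{Complexity.}
In each round an algorithm submits a batch of points, chosen from its own randomness and the answers of earlier rounds. All bounds on rounds and width hold on every execution.

\subsection{Paths and Picard Iterations}
Fix a step size $h$ such that $1/h$ is an integer, and let $n=T/h$. A \emph{path} is an element $y=(y_0,\dots,y_{n-1})$ of $(\R^d)^n$. We use the inner product $\ip{y}{y'}_h=h\sum_{i<n}\ip{y_i}{y'_i}$ and its norm $\|\cdot\|_h$. In this geometry,
\[F(y)=h\sum_{i<n}f(y_i)\]
is $1$-strongly convex and $\kappa$-smooth, and $\nabla F(y)=(\nabla f(y_i))_{i<n}$. Evaluating $s(y):=(s(y_i))_{i<n}$ takes one round.

Given a starting point $v_0$ and Gaussian vectors $\xi_i$, Langevin Monte Carlo (LMC) produces the path
\begin{equation}\label{eq:lmc}
y^\star_0=v_0,\qquad y^\star_{i+1}=y^\star_i-h\nabla f(y^\star_i)+\sqrt{2h}\,\xi_i .
\end{equation}
A Picard iteration evaluates the gradients in \eqref{eq:lmc} along a guess for $y^\star$, and sums the increments to obtain the next guess.

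\section{Technical Overview}

\paragraph{Recap of existing parallel methods.}
The Picard map contracts on time slices of length $\cO(1/\kappa)$, whereas Langevin dynamics needs time $\Theta(T)$ to mix. The diagonal schedule of \citet{zs} overlaps the work on different slices. Information still moves forward by only one slice per update, which accounts for the factor $\kappa T$.

\paragraph{Algorithmic novelty: acceleration on the whole path.}
We use no time slices. Informally, once the noise is fixed, \eqref{eq:lmc} says that a time derivative plus $\nabla F$ equals a known vector. The time derivative is a monotone operator, and linear equations involving it can be solved without queries. All of the oracle cost lies in $\nabla F$, whose condition number is $\kappa$ however long the path is. We apply the triple momentum method of \citet{tmm} to $F$, and in each iteration we pass its auxiliary variable through a nonexpansive map that encodes the dynamics. The iterates converge to $y^\star$ at rate $\rho^k$.

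\paragraph{Removing the dependence on the accuracy.}
Iterating until the error is $\varepsilon$ would cost $\sqrt\kappa\log(1/\varepsilon)$ rounds. We stop earlier. Every iterate is \emph{causal}: its $i$-th point depends only on $v_0,\xi_0,\dots,\xi_{i-1}$. The last iterate therefore has an explicit likelihood ratio with respect to LMC, which one more round computes. Once this ratio is bounded, rejection sampling among independent parallel copies corrects the iteration error. A second weight turns LMC into the proximal sampler and so corrects the discretization error as well.

\paragraph{Why the rate is optimal.}
A typical sample has norm about $\sqrt d$. We shift the target near that sphere by a vector of length nearly $\sqrt d$, while keeping its mode at the origin. The coordinates of the shift in a hidden frame decay almost like $\rho^k$, and each round reveals only one of them. The shift can be detected in a sample until its coordinates fall to polylogarithmic size. This takes about $\gamma^{-1}\log\sqrt d$ rounds.

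\paragraph{Related works and sources of the techniques.}
In scientific computing, Picard and waveform iterations have been accelerated by Chebyshev and convolution methods \citep{lubich,rwa}. Acceleration for the sum of a gradient and a monotone operator appears in \citet{clo}. Our nonexpansive map is an asymmetric form of the reflection used by \citet{lm}, and our energy function is the known one for triple momentum \citep[see][]{dst}. Rejection sampling of diffusion paths goes back to \citet{br}; it is used for log-concave sampling by \citet{ccrz}, and related corrections appear in parallel sampling \citep{auto,dog}. Our second weight combines the geometric-series estimator of a reciprocal \citep[see][]{lyne} with concentration of the linearization error, as exploited by \citet{fyc}. The lower bound uses a noise-tolerant variant of the sequential hard instance of \citet{dt}. We hide it in a random frame as in \citet{nem} and \citet{dg}, and localize it by a radial cutoff, a device also used by \citet{zsuz}.

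\section{Accelerated Picard Method for Strongly Log-concave Sampling}

\subsection{Algorithm}
Let
\[\lambda=\theta\Big(1-\frac{\rho^2}2\Big),\qquad \mu=\frac{\theta\rho}{2},\qquad \nu_0=\cN\Big(0,\frac{I}{2\kappa}\Big).\]
Given $v_0$ and $\xi$, the \emph{relaxation} of a path $w$ is the pair $(v,a)$ defined by
\begin{equation}\label{eq:relax}
a_i=\frac{w_i-v_i}{\lambda},\qquad v_{i+1}=v_i+ha_i+\sqrt{2h}\,\xi_i\qquad(0\le i<n).
\end{equation}
Thus $v$ is a discrete Ornstein--Uhlenbeck process attracted to $w$. The recursion makes no queries. It is linear with scalar coefficients, so a parallel prefix sum solves it. Algorithm~\ref{alg:prop} produces a weighted proposal, and Algorithm~\ref{alg:rej} turns such proposals into a sample.

\begin{algorithm}[ht]
\caption{Accelerated Picard proposal, with parameters $h,\sigma,K$}\label{alg:prop}
\begin{algorithmic}[1]
\STATE Draw $v_0\sim\cN(0,\sigma^2I)$ and $\xi_0,\dots,\xi_{n-1}\sim\cN(0,I)$ independently.
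\STATE Set the paths $y^0=0$, $z^1=0$ and $x^1=y^0-\theta^2s(y^0)$. \hfill(one round)
\FOR{$k=1,\dots,K$}
\STATE Set $y^k=(\rho x^k+2\theta z^k)/(1+\theta)$ and query $s(y^k)$. \hfill(one round)
\STATE Set $x^{k+1}=y^k-\theta^2s(y^k)$ and $w^k=\rho z^k+\theta\,(y^k-s(y^k))$.
\STATE Let $(v,a)$ be the relaxation of $w^k$, and set $z^{k+1}=v-\mu a$.
\ENDFOR
\STATE For the last pair $(v,a)$, set $r=a+s(v)$ and $\zeta_i=\xi_i+\sqrt{h/2}\;r_i$. \hfill(one round)
\STATE \textbf{Return} $X=v_n$ and $W=\exp\big(\frac12\sum_{i<n}(\|\xi_i\|^2-\|\zeta_i\|^2)\big)$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Parallel rejection, with threshold $M$}\label{alg:rej}
\begin{algorithmic}[1]
\STATE Generate $m=\lceil2MT\rceil$ independent weighted proposals $(X,W)$ in parallel.
\STATE Accept each one independently with probability $\min\{1,W/M\}$.
\STATE \textbf{Return} the accepted $X$ of smallest index, or a fresh draw from $\nu_0$ if none is accepted.
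\end{algorithmic}
\end{algorithm}

\paragraph{The corrected proposal.}
With the exact first-order oracle, we take $s=\nabla f$ and add one round to Algorithm~\ref{alg:prop}. Let $J=4T$. For each $i<n$, draw fresh standard Gaussians $\zeta_i',\eta_{i,1},\dots,\eta_{i,J-1}$ and put $\eta_{i,0}=(\zeta_i+\zeta'_i)/\sqrt2$. For $0\le l<J$ compute
\[X_{i,l}=v_i-h\nabla f(v_i)+\sqrt h\,\eta_{i,l},\qquad D_{i,l}=f(X_{i,l})-f(v_i)-\ip{\nabla f(v_i)}{X_{i,l}-v_i}\ \ge0,\]
and then
\begin{equation}\label{eq:omega}
\widehat\omega_i=e^{-D_{i,0}}\sum_{j=0}^{J-1}\prod_{l=1}^j\big(1-e^{-D_{i,l}}\big),\qquad
\omega_i=\one\{h\|\nabla f(v_i)\|^2\le d\}\,\min\Big\{\widehat\omega_i,\,1+\frac{\sqrt h}{T}\Big\}.
\end{equation}
The \emph{corrected proposal} is the point $X_{n-1,0}$ with weight $W\Omega$, where $\Omega=\prod_{i<n}\omega_i$.

\subsection{Theoretical Guarantees}
A parameter $\tau\in(0,\sqrt d\,]$ trades rounds against width. In both theorems we set
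\begin{equation}\label{eq:KM}
K=\Big\lceil\frac1\gamma\log\frac{126\,\kappa^{3/2}\sqrt d}{\tau}\Big\rceil,\qquad M=e^{2+(\tau+\tau^2)T}.
\end{equation}

\begin{theorem}[Approximate gradients]\label{thm:score}
Let Assumption~\ref{ass} hold, let $\varepsilon\in(0,1]$, and let $s$ be $\delta$-accurate with $\delta\le\min\{\varepsilon/5,\ \tau/(20\kappa)\}$. Take $1/h=\lceil60\kappa^2d/\varepsilon^2\rceil$ and $\sigma^2=1/(2\kappa)$. Then Algorithm~\ref{alg:rej}, with proposals from Algorithm~\ref{alg:prop}, uses $K+2$ rounds of width $\cO(M\kappa^2dT^2/\varepsilon^2)$, and its output law $\nu$ satisfies $\KL(\nu\|\pi)\le\varepsilon^2$.
\end{theorem}

\begin{theorem}[Exact first-order oracle]\label{thm:high}
Let Assumption~\ref{ass} hold and let $\varepsilon\in(0,1]$. Take $1/h=\lceil108\kappa^2(d+J)JT^2\rceil$ and $\sigma^2=1/(2\kappa)+h$. Then Algorithm~\ref{alg:rej}, with corrected proposals, uses $K+3$ rounds of width $\cO(M\kappa^2(d+T)T^6)$, and its output law $\nu$ satisfies $\KL(\nu\|\pi)\le\varepsilon^2$.
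\end{theorem}

Substituting two values of $\tau$ into \eqref{eq:KM} and using $1/\gamma\le\sqrt\kappa$ gives the following.

\begin{corollary}\label{cor:upper}
In both theorems:
\begin{enumerate}
\item[(a)] $\tau=1/T$ gives $\cO(\sqrt\kappa\log(\kappa dT))$ rounds and $M=\cO(1)$;
\item[(b)] $\tau=1/(8d)$ gives $\cO(\sqrt\kappa\log(2\kappa d))$ rounds for every $\varepsilon$, and $M=\cO((\kappa/\varepsilon)^{1/d})$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:delta}
\citet{zs} need only $\delta\le\varepsilon/5$. Our condition on $\delta$ is the same when $\varepsilon\le\tau/(4\kappa)$ and is stronger otherwise.
\end{remark}

\begin{remark}
\citet[Theorem 4.1]{zws} state a lower bound of $\widetilde\Omega(d)$ rounds for $\kappa=2$ and $\varepsilon=e^{-\Theta(d)}$. For randomized algorithms whose error is measured on the marginal law of the output, this conflicts with Theorem~\ref{thm:high}, which gives $\cO(\log d)$ rounds of polynomial width. Their argument fixes the random bits and shows that, with probability $1-d^{-\omega(1)}$ over the instance, the output avoids a set whose target mass is bounded below by $e^{-\Theta(d)}$. After averaging over the bits, this bounds the probability of hitting the set only by $d^{-\omega(1)}$. Such a bound does not exclude total variation error $e^{-\Theta(d)}$.
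\end{remark}

\subsection{Proof Sketch of Theorems~\ref{thm:score} and~\ref{thm:high}}
The full proofs are in Appendices~\ref{app:score} and~\ref{app:high}. The constants $\lambda$ and $\mu$ make the LMC path a fixed point of the iteration. They also satisfy $\lambda-\mu\ge h$, which makes the map $w^k\mapsto z^{k+1}$ nonexpansive (Lemma~\ref{lem:nonexp}). The triple momentum energy therefore still contracts, and for every realization of the noise,
\[\|r\|_h\ \le\ \underbrace{9\kappa^{3/2}\rho^K\big(\|v\|_h+\sqrt{dT}\big)}_{\text{iteration error}}\ +\ \underbrace{10\kappa\delta\sqrt T}_{\text{score error}}\]
(Lemma~\ref{lem:res}). Under the law tilted by $W$, the path $v$ is exactly LMC with score $s$. Under that law $\|v\|_h=\cO(\sqrt{dT})$, and hence $\log W\le(\tau+\tau^2)T$, outside an event of probability $2e^{-T}$ (Lemma~\ref{lem:tail}). Rejection sampling then reproduces the tilted law up to an error exponentially small in $T$ (Lemma~\ref{lem:rej}). For Theorem~\ref{thm:high}, we show that tilting further by $\Omega$ yields the proximal sampler, up to a loss of mass $\cO(e^{-T})$.

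\section{A Matching Lower Bound}

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ with the following property. Let $d\ge3$, $\kappa>1$ and $Q\ge1$. Suppose that a randomized algorithm with $R$ rounds of width $Q$ has total variation error at most $0.9$ for every $f\in C^\infty(\R^d)$ with $I\preceq\nabla^2f\preceq\kappa I$ and $\nabla f(0)=0$. Then
\[R\ \ge\ \frac1{2\gamma}\log\frac{d}{C\kappa^2(\log d)^4\log(dQ)}-2 .\]
This holds even if a query returns the value and all derivatives of $f$.
\end{theorem}

The proof is in Appendix~\ref{app:lower}. Let $R^\star(d,\kappa,\varepsilon,Q)$ be the least number of rounds in which an algorithm of width $Q$ with the exact first-order oracle attains total variation error $\varepsilon$, for all $f$ satisfying Assumption~\ref{ass} with $\nabla f(0)=0$.

\begin{corollary}\label{cor:sharp}
Let $d\to\infty$ and $\varepsilon\le0.9$.
\begin{enumerate}
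\item[(a)] Fix $c,A>0$. For every sufficiently large fixed $B$, if $2\le\kappa\le d^{1/2-c}$ and $\varepsilon\ge\exp(-d^A)$, then $R^\star(d,\kappa,\varepsilon,d^B)=\Theta(\sqrt\kappa\log d)$.
\item[(b)] Fix $\kappa_0>1$ and $q\in[0,1)$. If $\kappa_0\le\kappa\le d^{o(1)}$, $\log(1/\varepsilon)\le d^{o(1)}$, $Q\ge d^2$ and $\log Q=d^{q+o(1)}$, then
\[R^\star(d,\kappa,\varepsilon,Q)=\big(1-q+o(1)\big)\,\frac{\log d}{2\log\frac1{1-1/\sqrt\kappa}} .\]
\end{enumerate}
\end{corollary}
\begin{proof}
Both lower bounds follow from Theorem~\ref{thm:lower}, since $\gamma^{-1}\log d\to\infty$, and $\gamma\le\theta/\rho\le4/\sqrt\kappa$ for $\kappa\ge2$. For the upper bounds we use Theorem~\ref{thm:high}. In (a), $T$ is polynomially bounded in $d$ and we take $\tau=1/T$. In (b), $T=d^{o(1)}$. If $q=0$, we take $\tau=1/T$, which gives width $d^{1+o(1)}\le Q$. If $q>0$, we take $\tau=d^{q'/2}$ with $0<q'<q$. The width is then $\exp(d^{q'+o(1)})\le Q$ and $K=(1-q'+o(1))\frac{\log d}{2\gamma}$. Finally we let $q'\uparrow q$.
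\end{proof}

\section{Discussion and Conclusion}
At polynomial width, smooth strongly log-concave sampling takes $\Theta(\sqrt\kappa\log d)$ rounds for $2\le\kappa\le d^{1/2-c}$, from constant down to exponentially small error. For fixed $\kappa$, the leading term equals the number of steps that an optimal first-order optimization method needs to reduce the distance to a minimizer by a factor $\sqrt d$.

Several questions remain. Our lower bound is vacuous for $\kappa\ge\sqrt d$. Our width is at least linear in $d$, and we do not know whether width $d^{o(1)}$ is possible with logarithmically many rounds. We also do not know whether the extra condition on $\delta$ in Remark~\ref{rem:delta} is needed. Finally, the analysis uses convexity, so it does not improve the results of \citet{zs} for diffusion models.

\appendix

\section{Useful Tools}

\subsection{Known Results}

\begin{lemma}[{\citealp[Theorem 2.1.5]{nes}}]\label{lem:smooth}
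If $G$ is convex and $L$-smooth on a Euclidean space, then for all $y,y'$,
\[G(y')\ge G(y)+\ip{\nabla G(y)}{y'-y}+\tfrac1{2L}\|\nabla G(y')-\nabla G(y)\|^2 .\]
\end{lemma}

\begin{lemma}[{\citealp{bgl,chewi}}]\label{lem:slc}
Let $p$ be a $1$-strongly log-concave distribution on $\R^D$ with mode $x_p$, and let $X\sim p$. Then $\mathsf W_2^2(\nu,p)\le2\KL(\nu\|p)\le\FI(\nu\|p)$ for all $\nu$, and $\E\|X-x_p\|^2\le D$. For every $\ell$-Lipschitz function $\varphi$ and $t>0$, $\Pp(\varphi(X)>\E\varphi(X)+\ell\sqrt{2t})\le e^{-t}$.
\end{lemma}

\begin{lemma}[{\citealp[Lemma 2.2]{ball}}]\label{lem:cap}
If $u$ is uniform on the unit sphere of a $D$-dimensional subspace, then $\Pp(|\ip ux|\ge t)\le2\exp(-Dt^2/(2\|x\|^2))$ for every $x\neq0$ and $t>0$.
\end{lemma}

\begin{lemma}[{\citealp{vw,acv,celsz}}]\label{lem:interp}
Let Assumption~\ref{ass} hold and let $s$ be a $\delta$-accurate score. Let $x_t=x_0-ts(x_0)+\sqrt2B_t$ have law $p_t$, where $B$ is a Brownian motion independent of $x_0$. Then
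\[\partial_t\KL(p_t\|\pi)\le-\tfrac34\FI(p_t\|\pi)+\E\|\nabla f(x_t)-s(x_0)\|^2,\qquad \E\|\nabla f(x_t)\|^2\le\FI(p_t\|\pi)+2\kappa d .\]
\end{lemma}

The \emph{proximal sampler} with step size $h$ starts from $\bar X_{-1}\sim\nu_0$. For $i\ge0$, it draws $\bar Y_i\sim\cN(\bar X_{i-1},hI)$, and then $\bar X_i$ from the density proportional to $\exp(-f(x)-\|x-\bar Y_i\|^2/(2h))$. It is a Gibbs sampler and leaves $\pi$ invariant.

\begin{lemma}[{\citealp[Theorem 3]{ccsw}}]\label{lem:prox}
If $\pi$ is $1$-strongly log-concave, then $\KL(\mathrm{Law}(\bar X_{n-1})\|\pi)\le(1+h)^{-2n}\KL(\nu_0\|\pi)$.
\end{lemma}

\subsection{Initialization and Rejection}
We will often use $T\ge10$ and $e^{T/2}\ge100\kappa^2d^2/\varepsilon^2$, which follow from \eqref{eq:notation}.

\begin{lemma}\label{lem:init}
We have $\nu_0\le e^{dT/4}\pi$ and $e^{-T}\KL(\nu_0\|\pi)\le\varepsilon^2/100$.
\end{lemma}
\begin{proof}
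Normalize $f(0)=0$ and let $g=\nabla f(0)$. Since $\|g\|^2\le d$,
\[\tfrac12\|x+g\|^2-\tfrac d2\le f(x)\le\kappa\|x\|^2+\tfrac d2 .\]
Hence $\nu_0/\pi\le e^d\int e^{-\|x\|^2/2}\big/\int e^{-\kappa\|x\|^2}=(2e^2\kappa)^{d/2}\le e^{dT/4}$. It follows that $e^{-T}\KL(\nu_0\|\pi)\le(de^{-T/2})(Te^{-T/2}/4)\le\varepsilon^2/100$.
\end{proof}

\begin{lemma}\label{lem:rej}
Let $(X,W)$ be a proposal with $W\ge0$, and let $\bar\nu$ be a probability measure. Suppose that
\[\E[W\one\{X\in\cdot\}]\le\bar\nu(\cdot),\qquad \E\min\{W,M\}\ge1-20e^{-T},\qquad \KL(\bar\nu\|\pi)\le\varepsilon^2/2 .\]
Then the output law $\nu$ of Algorithm~\ref{alg:rej} satisfies $\KL(\nu\|\pi)\le\varepsilon^2$.
\end{lemma}
\begin{proof}
Write $\E\min\{W,M\}=1-p$, so that $0\le p\le20e^{-T}\le\varepsilon^4/500$. An accepted proposal has law $\nu_a=\E[\min\{W,M\}\one\{X\in\cdot\}]/(1-p)$. By the first hypothesis, $\bar\nu=(1-p)\nu_a+p\nu'$ for a probability measure $\nu'$. Using $\bar\nu\ge(1-p)\nu_a$, $\bar\nu\ge p\nu'$ and $\KL(\nu'\|\pi)\ge0$,
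\[\KL(\bar\nu\|\pi)\ge(1-p)\KL(\nu_a\|\pi)+(1-p)\log(1-p)+p\log p\ge(1-p)\KL(\nu_a\|\pi)-2\sqrt p .\]
Thus $\KL(\nu_a\|\pi)\le0.6\,\varepsilon^2$. All proposals are rejected with probability $(1-(1-p)/M)^m\le e^{-T}$. Convexity of $\KL$ and Lemma~\ref{lem:init} give $\KL(\nu\|\pi)\le0.6\,\varepsilon^2+e^{-T}\KL(\nu_0\|\pi)\le\varepsilon^2$.
\end{proof}

\section{Proofs for the Accelerated Picard Method}\label{app:score}

In Sections~\ref{sec:b1}--\ref{sec:b3} we assume that $h\le1/\kappa$, $\sigma\le1$, $\delta\le\min\{1,\tau/(20\kappa)\}$, and that $K$ is given by \eqref{eq:KM}. These conditions hold in both theorems.

\subsection{One Step Analysis of the Relaxation}\label{sec:b1}

\begin{lemma}\label{lem:nonexp}
Consider the relaxations of two paths with the same $v_0$ and $\xi$. Let $\Delta w,\Delta v,\Delta a$ be the differences of the corresponding paths, and let $\Delta z=\Delta v-\mu\Delta a$. Then
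\[\|\Delta z\|_h\le\|\Delta w\|_h,\qquad\|\Delta v\|_h\le\|\Delta w\|_h,\qquad\|\Delta a\|_h\le2\sqrt\kappa\,\|\Delta w\|_h .\]
\end{lemma}
\begin{proof}
We have $\lambda-\mu=\theta^2(2+\rho)/2\ge h$ and $\lambda+\mu=\theta(1+\rho\theta/2)\ge\theta$. By \eqref{eq:relax}, $\Delta w=\Delta v+\lambda\Delta a$, $\Delta v_{i+1}=\Delta v_i+h\Delta a_i$ and $\Delta v_0=0$. Therefore
\begin{align*}
\frac{\|\Delta w\|_h^2-\|\Delta z\|_h^2}{\lambda+\mu}
&=h\sum_{i<n}\big(2\ip{\Delta v_i}{\Delta a_i}+(\lambda-\mu)\|\Delta a_i\|^2\big)\\
&\ge\sum_{i<n}\big(\|\Delta v_{i+1}\|^2-\|\Delta v_i\|^2\big)=\|\Delta v_n\|^2\ge0 .
\end{align*}
The other two bounds follow from $\Delta v=\frac{\mu\Delta w+\lambda\Delta z}{\lambda+\mu}$ and $\Delta a=\frac{\Delta w-\Delta z}{\lambda+\mu}$.
\end{proof}

\subsection{Convergence of the Iteration}

\begin{lemma}\label{lem:res}
For every $v_0$ and $\xi$, the final path $v$ and residual $r$ of Algorithm~\ref{alg:prop} satisfy
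\[\|r\|_h\le9\kappa^{3/2}\rho^K\big(\|v\|_h+\sqrt{dT}\big)+10\kappa\delta\sqrt T .\]
\end{lemma}
\begin{proof}
In this proof all norms and inner products are those of path space, and $\bar\delta=\delta\sqrt T$.

\emph{The fixed point.} Let $y^\star$ be the path \eqref{eq:lmc}, and set
\[a^\star=-\nabla F(y^\star),\qquad x^\star=y^\star+\theta^2a^\star,\qquad w^\star=y^\star+\lambda a^\star,\qquad z^\star=y^\star-\mu a^\star .\]
The relaxation of $w^\star$ is $(y^\star,a^\star)$. Since $\rho\theta^2=2\theta\mu$ and $\lambda=\theta-\rho\mu$, we also have
\[y^\star=\frac{\rho x^\star+2\theta z^\star}{1+\theta},\qquad w^\star=\rho z^\star+\theta\big(y^\star-\nabla F(y^\star)\big).\]
So the starred paths form a fixed point of the loop with exact gradients. A tilde will denote the difference from this fixed point, as in $\tilde y^k=y^k-y^\star$.

\emph{The error recursion.} Let $L=\kappa-1$, so that $(1-\theta^2)/L=\theta^2$. The function
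\[G(y)=F(y^\star+y)-F(y^\star)-\ip{\nabla F(y^\star)}{y}-\tfrac12\|y\|^2\]
is convex and $L$-smooth, with $G(0)=0$ and $\nabla G(0)=0$. For $k\ge0$ put
\[g^k=\nabla G(\tilde y^k),\qquad u^k=\tilde y^k-\frac{g^k}L,\qquad\phi_k=G(\tilde y^k)-\frac{\|g^k\|^2}{2L},\qquad e^k=s(y^k)-\nabla F(y^k).\]
Then $\|e^k\|\le\bar\delta$, and the updates read
\[\tilde x^{k+1}=(1-\theta^2)u^k-\theta^2e^k\quad(k\ge0),\qquad\tilde w^k=\rho\tilde z^k-\theta g^k-\theta e^k\quad(k\ge1).\]
For $k\ge1$ define $\hat z^k=\tilde z^k-\mu e^{k-1}$ and $\hat w^k=\rho\hat z^k-\theta g^k$. The update of $y^k$ becomes $\tilde y^k=\rho^2u^{k-1}+\frac{2\theta}{1+\theta}\hat z^k$, which is equivalent to
\begin{equation}\label{eq:key}
(1-\theta^2)(u^k-\rho^2u^{k-1})=2\rho\theta\hat z^k-\theta^2g^k .
\end{equation}
Since $\mu\le\theta/2$, and $\|\tilde z^{k+1}\|\le\|\tilde w^k\|$ by Lemma~\ref{lem:nonexp},
\begin{equation}\label{eq:pert}
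\|\tilde w^k\|\le\|\hat w^k\|+\tfrac32\theta\bar\delta,\qquad\|\hat z^{k+1}\|\le\|\hat w^k\|+2\theta\bar\delta .
\end{equation}

\emph{The energy.} We apply Lemma~\ref{lem:smooth} with $(y,y')$ equal to $(0,\tilde y^k)$, $(\tilde y^k,0)$ and $(\tilde y^k,\tilde y^{k-1})$. After rearranging, the three inequalities are
\[\phi_k\ge0,\qquad\phi_k\le\ip{g^k}{u^k},\qquad\phi_k-\phi_{k-1}\le\ip{g^k}{u^k-u^{k-1}} .\]
Adding the last two with weights $1-\rho^2$ and $\rho^2$, and using \eqref{eq:key}, gives
\[(1-\theta^2)(\phi_k-\rho^2\phi_{k-1})\le\ip{g^k}{2\rho\theta\hat z^k-\theta^2g^k}=\rho^2\|\hat z^k\|^2-\|\hat w^k\|^2 .\]
Define $\mathcal E_k=\big((1-\theta^2)\phi_{k-1}+\|\hat z^k\|^2\big)^{1/2}$. The last display says that
\[(1-\theta^2)\phi_k+\|\hat w^k\|^2\le\rho^2\mathcal E_k^2 .\]
By \eqref{eq:pert} and the triangle inequality in $\R^2$, both $\mathcal E_{k+1}$ and $\|\tilde w^k\|$ are at most $\rho\mathcal E_k+2\theta\bar\delta$. As $\theta=1-\rho$, we obtain
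\begin{equation}\label{eq:wK}
\|\tilde w^K\|\le\rho^K\mathcal E_1+2\bar\delta .
\end{equation}

\emph{The initial energy.} We have $\tilde y^0=-y^\star$, so $\phi_0\le\frac\kappa2\|y^\star\|^2$. Also $\hat z^1=-y^\star+\mu a^\star-\mu e^0$ and $\|a^\star\|\le\kappa\|y^\star\|+\sqrt{dT}$. Hence
\[\mathcal E_1\le\Big(\sqrt{\tfrac\kappa2}+1+\tfrac{\sqrt\kappa}2\Big)\|y^\star\|+\sqrt{dT}\le\tfrac94\sqrt\kappa\,\big(\|y^\star\|+\sqrt{dT}\big).\]
Lemma~\ref{lem:nonexp} gives $\|y^\star\|\le\|v\|+\|\tilde w^K\|$. Since $\tau\le\sqrt d$, \eqref{eq:KM} gives $\frac94\sqrt\kappa\rho^K\le\frac14$. We substitute into \eqref{eq:wK} and move the term containing $\|\tilde w^K\|$ to the left:
\[\|\tilde w^K\|\le3\sqrt\kappa\,\rho^K\big(\|v\|+\sqrt{dT}\big)+3\bar\delta .\]

\emph{The residual.} Write $r=(a-a^\star)+(\nabla F(v)-\nabla F(y^\star))+(s(v)-\nabla F(v))$. By Lemma~\ref{lem:nonexp}, $\|r\|\le(2\sqrt\kappa+\kappa)\|\tilde w^K\|+\bar\delta\le3\kappa\|\tilde w^K\|+\bar\delta$. This proves the claim.
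\end{proof}

\subsection{Change of Measure}\label{sec:b3}
Let $\Pp$ be the law of the randomness in one proposal, and define $\mathrm d\tP=W\,\mathrm d\Pp$.

\begin{lemma}\label{lem:tilt}
$\tP$ is a probability measure. Under $\tP$, the vectors $v_0\sim\cN(0,\sigma^2I)$ and $\zeta_0,\dots,\zeta_{n-1}\sim\cN(0,I)$ are independent. Each $r_i$ is a function of $(v_0,\zeta_0,\dots,\zeta_{i-1})$, and
\begin{equation}\label{eq:vlmc}
v_{i+1}=v_i-hs(v_i)+\sqrt{2h}\,\zeta_i .
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{eq:vlmc} follows from \eqref{eq:relax} and the definitions of $r$ and $\zeta$. All updates other than the relaxation act on each time index separately. In the relaxation, $v_i$ and $a_i$ depend only on $v_0$, $w_0,\dots,w_i$ and $\xi_0,\dots,\xi_{i-1}$. By induction on $k$, the $i$-th point of every iterate is a function of $(v_0,\xi_0,\dots,\xi_{i-1})$, and hence so is $r_i$.

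For fixed $v_0$, the map $\xi\mapsto\zeta$ thus translates each block by a measurable function of the earlier blocks. It is a bijection whose inverse has the same form, and it preserves Lebesgue measure by Fubini's theorem. Finally, $W$ times the standard Gaussian density at $\xi$ equals the standard Gaussian density at $\zeta$.
\end{proof}

\begin{lemma}\label{lem:tail}
$\tP\big(\log W>(\tau+\tau^2)T\big)\le2e^{-T}$.
\end{lemma}
\begin{proof}
We work under $\tP$. Let $\bar v$ solve \eqref{eq:vlmc} with $\nabla f$ in place of $s$ and with $\bar v_0=v_0$. The map $x\mapsto x-h\nabla f(x)$ is $(1-h)$-Lipschitz. By induction on $i$,
\[\|v_i-\bar v_i\|\le\delta\qquad\text{and}\qquad\tE\|\bar v_i-x_{\min}\|^2\le2d,\]
where the second induction uses $(1-h)^2\,2d+2hd\le2d$. Hence $\tE\|\bar v\|_h\le(1+\sqrt2)\sqrt{dT}$.

Changing $(v_0,\zeta)$ by $(\Delta v_0,\Delta\zeta)$ changes $\bar v_i$ by at most
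\[(1-h)^i\|\Delta v_0\|+\sqrt{2h}\sum_{j<i}(1-h)^{i-1-j}\|\Delta\zeta_j\| .\]
By Young's convolution inequality, $\|\bar v\|_h$ changes by at most $\|\Delta v_0\|+(2\sum_j\|\Delta\zeta_j\|^2)^{1/2}$. It is therefore a $\sqrt3$-Lipschitz function of the standard Gaussian vector $(v_0/\sigma,\zeta)$. By Lemma~\ref{lem:slc}, with probability at least $1-e^{-T}$,
\[\|v\|_h+\sqrt{dT}\le(2+\sqrt2)\sqrt{dT}+\sqrt{6T}+\delta\sqrt T\le7\sqrt{dT}.\]
On this event, Lemma~\ref{lem:res} gives $\|r\|_h\le(63\kappa^{3/2}\sqrt d\,\rho^K+10\kappa\delta)\sqrt T\le\tau\sqrt T$.

Now $\log W=S+\frac14\|r\|_h^2$, where $S=-\sqrt{h/2}\sum_i\ip{r_i}{\zeta_i}$. By Lemma~\ref{lem:tilt} the $r_i$ are predictable, so $\tE\exp(tS-\frac{t^2}4\|r\|_h^2)=1$ for all $t$. Markov's inequality with $t=2/\tau$ shows that $S\le\frac{\tau T}2+\frac{\|r\|_h^2}{2\tau}$ with probability at least $1-e^{-T}$. On both events together, $\log W\le\tau T+\tau^2T/4$.
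\end{proof}

\subsection{Proof of Theorem~\ref{thm:score}}
The number of rounds is $K+2$ and the width is $mn$, as claimed. Let $\bar\nu$ be the law of $v_n$ under $\tP$. Then $\E[W\one\{X\in\cdot\}]=\bar\nu$, and Lemma~\ref{lem:tail} gives $\E\min\{W,M\}\ge\tP(W\le M)\ge1-2e^{-T}$. By Lemma~\ref{lem:rej}, it remains to show that $\KL(\bar\nu\|\pi)\le\varepsilon^2/2$.

This is the usual analysis of LMC. Interpolate one step of \eqref{eq:vlmc} by $x_t=v_i-ts(v_i)+\sqrt2B_t$ for $t\in[0,h]$, and let $p_t$ be its law. Write $\FI=\FI(p_t\|\pi)$ and $\Delta^2=\tE\|\nabla f(x_t)-s(v_i)\|^2$. By smoothness and Lemma~\ref{lem:interp},
\[\Delta\le\delta+\kappa h\big(\tE\|s(v_i)\|^2\big)^{1/2}+\kappa\sqrt{2hd}\le\delta+\kappa h\big(\Delta+\sqrt{\FI}+\sqrt{2\kappa d}\big)+\kappa\sqrt{2hd}.\]
Since $\kappa h\le1/60$, this gives $\Delta^2\le4\delta^2+\frac14\FI+10\kappa^2hd$. By Lemmas~\ref{lem:interp} and~\ref{lem:slc},
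\[\partial_t\KL(p_t\|\pi)\le-\KL(p_t\|\pi)+4\delta^2+10\kappa^2hd .\]
We integrate over the $n$ steps and use Lemma~\ref{lem:init}:
\[\KL(\bar\nu\|\pi)\le e^{-T}\KL(\nu_0\|\pi)+4\delta^2+10\kappa^2hd\le\Big(\frac1{100}+\frac4{25}+\frac16\Big)\varepsilon^2\le\frac{\varepsilon^2}2 .\]
This completes the proof. \qed

\section{Proofs for the Corrected Proposal}\label{app:high}

Here $s=\nabla f$, and $h,\sigma$ are as in Theorem~\ref{thm:high}. We work under $\tP$. The additional Gaussians are independent of $(v_0,\xi)$, so under $\tP$ they remain standard Gaussians independent of $(v_0,\zeta)$. Put $\eta'_i=(\zeta_i-\zeta'_i)/\sqrt2$. Then $v_0$ and all the vectors $\eta_{i,l},\eta'_i$ are independent, the latter are standard Gaussians, and \eqref{eq:vlmc} reads
\begin{equation}\label{eq:split}
v_{i+1}=X_{i,0}+\sqrt h\,\eta'_i .
\end{equation}
Let $\tE_i$ denote expectation conditional on $v_0$ and on the Gaussians of the steps before $i$; these determine $v_i$. Call $y\in\R^d$ \emph{good} if $h\|\nabla f(y)\|^2\le d$. Set
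\[\epsilon_0=\sqrt h/T,\qquad p_0=4J^2e^{-J}.\]
Since $J=4T$, we have $n\le2180\kappa^2dT^5$. Hence $4nJ^2\le1400\,T^7e^{T/2}\le e^{3T}$ for $T\ge10$. It follows that
\begin{equation}\label{eq:numerics}
np_0\le e^{-T},\qquad n\epsilon_0^2=1/T,\qquad 4^{-J}\le e^{-3T/2}\le\epsilon_0/3,\qquad \epsilon_0\le1/10 .
\end{equation}

\subsection{One Step Analysis of the Weights}

\begin{lemma}\label{lem:omega}
If $v_i$ is good, then $\tE_i\,\omega_i\ge1-p_0$. For every $v_i$ and every $t>0$, $\tE_i\,\omega_i^t\le\exp(tp_0+t^2\epsilon_0^2/2)$.
\end{lemma}
\begin{proof}
If $v_i$ is not good, then $\omega_i=0$. So assume that it is good. We can write $D_{i,l}=D(\eta_{i,l})$ for a function $D\ge0$ determined by $v_i$.

Let $B$ be the ball of radius $\sqrt d+\sqrt{2J}$ about the origin. Its Gaussian measure is at least $1-e^{-J}$. If $\eta_{i,l}\in B$, then $\|X_{i,l}-v_i\|^2\le h(2\sqrt d+\sqrt{2J})^2\le6h(d+J)$. Since $\nabla D(\eta_{i,l})=\sqrt h\,(\nabla f(X_{i,l})-\nabla f(v_i))$, on $B$ we have
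\[D\le3\kappa h(d+J)\le\tfrac14,\qquad\|\nabla D\|\le\kappa h\sqrt{6(d+J)}\le\frac{\epsilon_0}{3\sqrt{2J}} .\]
Apply Lemma~\ref{lem:slc} to the composition of $D$ with the projection onto $B$, and to its negative. With probability at least $1-3Je^{-J}$, the smallest value $D_-$ and the largest value $D_+$ among $D_{i,0},\dots,D_{i,J-1}$ satisfy $D_+\le\frac14$ and $D_+-D_-\le2\epsilon_0/3$. On this event, summing the geometric series in \eqref{eq:omega} and using \eqref{eq:numerics} gives
\begin{equation}\label{eq:window}
1-\epsilon_0\le e^{D_--D_+}(1-4^{-J})\le\widehat\omega_i\le e^{D_+-D_-}\le1+\epsilon_0 .
\end{equation}

Let $Z=\tE_i\,e^{-D_{i,0}}$. Then $1-Z\le\tE_i\,D_{i,0}\le\kappa hd\le\frac14$. By independence,
\begin{equation}\label{eq:unbiased}
\tE_i[\widehat\omega_i\mid\eta_{i,0},\eta'_i]=\frac{e^{-D_{i,0}}}{Z}\big(1-(1-Z)^J\big).
\end{equation}
Thus $1-4^{-J}\le\tE_i\,\widehat\omega_i\le1$. We always have $\widehat\omega_i\le J$, and $\omega_i=\widehat\omega_i$ when \eqref{eq:window} holds. Hence $\tE_i\,\omega_i\ge1-4^{-J}-3J^2e^{-J}\ge1-p_0$.

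Finally, $\bar\omega=\max\{\omega_i,1-\epsilon_0\}$ lies in $[1-\epsilon_0,1+\epsilon_0]$, and $\tE_i\,\bar\omega\le1+3Je^{-J}\le1+p_0$. Since $\omega_i^t\le e^{t(\bar\omega-1)}$, Hoeffding's lemma gives the moment bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:high}}
The correction uses one more round, of width $mnJ$. This gives the stated complexity. We check the three hypotheses of Lemma~\ref{lem:rej} for the corrected proposal, with $\bar\nu=\mathrm{Law}(\bar X_{n-1})$. The third follows from Lemmas~\ref{lem:prox} and~\ref{lem:init}, because $(1+h)^{-2n}\le e^{-T}$.

\emph{Domination.} Given $v_i$, the point $X_{i,0}$ has law $\cN(v_i-h\nabla f(v_i),hI)$. Multiplying this density by $e^{-D_{i,0}}/Z$ gives the probability density proportional to $\exp(-f(x)-\|x-v_i\|^2/(2h))$. By \eqref{eq:split}, \eqref{eq:unbiased} and $\omega_i\le\widehat\omega_i$, the transition $v_i\mapsto(X_{i,0},v_{i+1})$ weighted by $\omega_i$ is dominated by the transition $\bar Y_i\mapsto(\bar X_i,\bar Y_{i+1})$ of the proximal sampler. Moreover $v_0$ has the law of $\bar Y_0$. By induction,
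\begin{equation}\label{eq:dom}
\tE\Big[\one\{v_i\in\cdot\}\prod_{j<i}\omega_j\Big]\le\mathrm{Law}(\bar Y_i),\qquad\tE\big[\Omega\,\one\{X_{n-1,0}\in\cdot\}\big]\le\bar\nu .
\end{equation}
The second inequality is the first hypothesis.

\emph{Total mass.} By Lemma~\ref{lem:init} and the invariance of $\pi$, we have $\mathrm{Law}(\bar Y_i)\le e^{dT/4}\,\pi*\cN(0,hI)$. By Lemma~\ref{lem:slc}, a draw $Y$ from $\pi*\cN(0,hI)$ satisfies $\|Y-x_{\min}\|\le2(\sqrt d+\sqrt{10dT})$ with probability at least $1-2e^{-5dT}$. In that case $h\|\nabla f(Y)\|^2\le88h\kappa^2dT\le d$. So $\bar Y_i$ fails to be good with probability at most $2e^{-4T}\le p_0$. By \eqref{eq:dom} and Lemma~\ref{lem:omega},
\[1-\tE\,\Omega=\sum_{i<n}\tE\Big[(1-\tE_i\,\omega_i)\prod_{j<i}\omega_j\Big]\le2np_0\le2e^{-T}.\]

\emph{Truncation.} Lemma~\ref{lem:omega} with $t=T+1$, together with \eqref{eq:numerics}, gives
\[\tE\,\Omega^{T+1}\le\exp\Big((T+1)e^{-T}+\frac{(T+1)^2}{2T}\Big)\le e^T .\]
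Hence $\tE[\Omega\one\{\Omega>e^2\}]\le e^{-2T}\tE\,\Omega^{T+1}\le e^{-T}$. Using also Lemma~\ref{lem:tail},
\[\E\min\{W\Omega,M\}\ge\tE\big[\Omega\,\one\{\Omega\le e^2,\ W\le e^{-2}M\}\big]\ge1-(2+1+2e^2)e^{-T}\ge1-20e^{-T}.\]
This is the second hypothesis, and Lemma~\ref{lem:rej} completes the proof. \qed

\section{Proof of the Lower Bound}\label{app:lower}

Apart from $\theta,\rho,\gamma$, the notation of this appendix is independent of the preceding ones. Suppose that the bound of Theorem~\ref{thm:lower} fails, so that
\begin{equation}\label{eq:contra}
\rho^{R+2}\sqrt d\ \ge\ \kappa(\log d)^2\sqrt{C\log(dQ)} .
\end{equation}
We will find an instance on which the error exceeds $0.9$. Let $N=R+1$. For large $C$, \eqref{eq:contra} implies
\[d\ge2000,\qquad(R+2)\gamma\le\tfrac12\log d,\qquad N\le\sqrt\kappa\log d\le d/2 .\]
Let $C_0\ge1$ be the absolute constant chosen in \eqref{eq:cutoff} below, and define
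\[b=\frac\rho{\log d},\qquad t=\theta(1+b),\qquad L=\frac{\kappa}{1+b}-1,\qquad\eta=\frac b{100},\qquad\Lambda=\frac{\eta\sqrt d}{C_0},\]
\[\Gamma=1+8\sqrt{\log(200d^2Q)}\ \ge11,\qquad c_j=t\Lambda(1-t)^{j-1}\quad(1\le j\le N).\]
We have $L>0$, because $\kappa-1=\kappa\rho(1+\theta)>b$. Bernoulli's inequality gives $1-t=\rho(1-\theta/\log d)\ge\rho^{1+1/\log d}$. Hence $0<t<1$ and $(1-t)^R\ge\rho^R/2$. For large $C$, \eqref{eq:contra} now yields
\begin{equation}\label{eq:margin}
\theta b\,c_N\ \ge\ \frac{\rho^{R+2}\sqrt d}{200\,C_0\,\kappa(\log d)^2}\ \ge\ 2\Gamma .
\end{equation}

\subsection{A Noise-tolerant Chain}
Let $e_1,\dots,e_N$ be the standard basis of $\R^N$ and let $c=(c_1,\dots,c_N)$. Define
\[p_k=\sum_{j<k}c_je_j+\frac{c_k}te_k\quad(1\le k\le N),\qquad p_{N+1}=c,\qquad\ell_k(u)=\Big\langle p_k,\,u+\Big(1+\frac1L\Big)c\Big\rangle .\]
Summing the geometric series gives $\|p_k\|\le\|p_k\|_1\le\Lambda$. For $1\le k\le N+1$, consider the Moreau envelope
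\begin{equation}\label{eq:moreau}
\Phi_k(y)=\min_{u\in\R^N}\Big\{\max_{j\le k}\ell_j(u)+\frac L2\|y-u\|^2\Big\},\qquad\Phi=\Phi_{N+1}.
\end{equation}
It is convex, $L$-smooth and $\Lambda$-Lipschitz, and for $k\le N$ it depends only on $y_1,\dots,y_k$. A point $u$ attains the minimum exactly when $L(y-u)$ is a subgradient of $\max_{j\le k}\ell_j$ at $u$. In that case $\nabla\Phi_k(y)=L(y-u)$.

\begin{lemma}\label{lem:chain}
We have $\nabla\Phi(-c)=c$. If $1\le k\le N$ and $|y_j|\le\Gamma$ for all $j\ge k$, then $\Phi(y)=\Phi_k(y)$.
\end{lemma}
\begin{proof}
All the $\ell_j$ vanish at $u=-(1+1/L)c$. So $p_{N+1}=c=L(-c-u)$ is a subgradient of their maximum at $u$, which proves the first claim.

For the second, let $u=y-g/L$ attain the minimum defining $\Phi_k(y)$. Then $g$ is a convex combination of $p_1,\dots,p_k$, so $g_k\le c_k/t$ and $g_j=0$ for $j>k$. Put $\bar u=u+(1+1/L)c$, with the conventions $\bar u_{N+1}=0$ and $e_{N+1}=0$. For $k\le j\le N$,
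\[\bar u_j\ge-\Gamma-\frac{c_j}{tL}+\Big(1+\frac1L\Big)c_j,\qquad\bar u_{j+1}\le\Gamma+\Big(1+\frac1L\Big)(1-t)c_j .\]
Since $(L+1)t^2=1+b$ and $tL\le1/\theta$, \eqref{eq:margin} gives
\[\bar u_j-\bar u_{j+1}\ge\frac{(L+1)t^2-1}{tL}\,c_j-2\Gamma\ge\theta b\,c_N-2\Gamma\ge0 .\]
Now $p_j-p_{j+1}=\frac{(1-t)c_j}{t}(e_j-e_{j+1})$, so $\ell_k(u)\ge\ell_{k+1}(u)\ge\dots\ge\ell_{N+1}(u)$. Using this $u$ in the definition of $\Phi(y)$ shows that $\Phi(y)\le\Phi_k(y)$. The reverse inequality is immediate from \eqref{eq:moreau}.
\end{proof}

\subsection{The Hard Distributions}
Let $\varphi$ be a smooth probability density supported in the ball of radius $1/\kappa$ about the origin of $\R^N$. Put $\Psi_k=\Phi_k*\varphi-(\Phi*\varphi)(0)$ and $\Psi=\Psi_{N+1}$. Then $\Psi$ is $C^\infty$, convex, $L$-smooth and $\Lambda$-Lipschitz. It satisfies $\Psi(0)=0$ and $\|\nabla\Psi(-c)-c\|\le L/\kappa\le1$.

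Fix once and for all a smooth $\chi:\R\to[0,1]$ that is supported in $[\frac14,4]$ and equals $1$ on $[\frac12,2]$. Let $\chi_d(x)=\chi(\|x\|/\sqrt d)$. For a $d\times N$ matrix $U$ with orthonormal columns $U_1,\dots,U_N$, define
\[f_{U,k}(x)=\tfrac12\|x\|^2+\chi_d(x)\,\Psi_k(U^\top x),\qquad f_U=f_{U,N+1},\qquad\pi_U\propto e^{-f_U}.\]
For $k\le N$, the function $f_{U,k}$ depends on $U$ only through $U_1,\dots,U_k$.

We have $\|\nabla\chi_d\|=\cO(d^{-1/2})$ and $\|\nabla^2\chi_d\|_{\mathrm{op}}=\cO(d^{-1})$. On the support of $\chi_d$ we have $|\Psi(U^\top x)|\le4\Lambda\sqrt d$. By the product rule, there is a constant $C_0\ge1$, depending only on $\chi$, such that
\begin{equation}\label{eq:cutoff}
\begin{gathered}
\|\nabla f_U(x)-x\|\le C_0\Lambda=\eta\sqrt d,\\
\big\|\nabla^2f_U(x)-I-\chi_d(x)\,U\nabla^2\Psi(U^\top x)U^\top\big\|_{\mathrm{op}}\le C_0\Lambda/\sqrt d=\eta .
\end{gathered}
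\end{equation}
Thus $(1-\eta)I\preceq\nabla^2f_U\preceq(1+L+\eta)I$. Since $\kappa-(1+L)\ge\kappa b/2\ge2\kappa\eta$, we have $1+L+\eta\le\kappa(1-\eta)$. Also $\nabla f_U(0)=0$. So $f_U(\cdot/\sqrt{1-\eta})$ belongs to the class in Theorem~\ref{thm:lower}. The scaling does not depend on $U$, so we may regard the algorithm as a sampler for the distributions $\pi_U$.

\begin{lemma}\label{lem:mass}
Let $S=\{x:\frac12\sqrt d\le\|x\|\le2\sqrt d\}$ and $A_U=\{x\in S:|\ip{U_N}x|\ge\Gamma\}$. Then $\pi_U(A_U)\ge0.97$.
\end{lemma}
\begin{proof}
Let $\pi'\propto\exp(-\frac12\|x\|^2-\Psi(U^\top x))$. By \eqref{eq:cutoff} and $\|\nabla\Psi\|\le\Lambda$, both $\pi_U$ and $\pi'$ have Fisher information at most $\eta^2d$ relative to $\cN(0,I)$. By Lemma~\ref{lem:slc}, both are within $\eta\sqrt d$ of $\cN(0,I)$ in $\mathsf W_2$. Under $\cN(0,I)$ we have $\E(\|x\|-\sqrt d)^2\le\E(\|x\|^2-d)^2/d=2$. By Markov's inequality, each of $\pi_U$ and $\pi'$ gives the complement of $S$ mass at most $4(\eta+\sqrt{2/d})^2\le0.01$.

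Under $\pi'$, the vector $y=U^\top x$ has density proportional to $\exp(-\frac12\|y\|^2-\Psi(y))$. This law is $1$-strongly log-concave, and its mode is within distance $1$ of $-c$. By Lemma~\ref{lem:slc} and Markov's inequality, $\|y+c\|\le1+10\sqrt N$ with probability at least $0.99$. Since $\sqrt N\le N\le1/(\theta b)$, \eqref{eq:margin} gives $c_N\ge2\Gamma\sqrt N\ge\Gamma+1+10\sqrt N$. Hence $\pi'(A_U)\ge0.98$.

The densities of $\pi_U$ and $\pi'$ are proportional on $S$. Therefore $\pi_U(A_U)=\pi_U(S)\,\pi'(A_U)/\pi'(S)\ge0.99\cdot0.98\ge0.97$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Draw $U$ uniformly among orthonormal frames, independently of the algorithm's randomness, and condition on that randomness. We extend the algorithm arbitrarily to transcripts that no admissible potential produces. Consider the \emph{reference run}, in which the queries of round $k$ are answered using $f_{U,k}$. We regard its output as the only point of round $N=R+1$.

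The points of round $k$ in the reference run are functions of $U_1,\dots,U_{k-1}$. Given these columns, each $U_j$ with $j\ge k$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. For a point $x$ of round $k$ with $\|x\|\le4\sqrt d$, Lemma~\ref{lem:cap} gives
\[\Pp\big(|\ip{U_j}x|\ge\Gamma-1\big)\le2e^{-(\Gamma-1)^2/64}=\frac1{100\,d^2Q}.\]
There are at most $N^2Q\le d^2Q$ pairs $(x,j)$. So with probability at least $0.99$, every point $x$ of every round $k$ satisfies
\begin{equation}\label{eq:event}
\|x\|>4\sqrt d\qquad\text{or}\qquad|\ip{U_j}x|<\Gamma-1\ \text{ for all }j\ge k .
\end{equation}

If a query $x$ of round $k$ satisfies \eqref{eq:event}, then $f_U=f_{U,k}$ in a neighborhood of $x$. In the first case the cutoff vanishes near $x$. In the second case Lemma~\ref{lem:chain} applies, because $\varphi$ is supported in the unit ball. By induction on the rounds, whenever \eqref{eq:event} holds for all points, the run on $f_U$ coincides with the reference run. Its output then satisfies \eqref{eq:event} with $k=N$, and so lies outside $A_U$.

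We now average over the algorithm's randomness and exchange the order of integration. This gives a frame $U$ for which the output law $\nu$ satisfies $\nu(A_U)\le0.01$. By Lemma~\ref{lem:mass}, $\TV(\nu,\pi_U)\ge0.96$, contradicting the assumed accuracy. \qed

\end{document}
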